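\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\allowdisplaybreaks

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathbf K}
\newcommand{\tor}{\mathsf t}
\newcommand{\uni}{\mathsf n}
\newcommand{\rr}{\mathfrak r}
\newcommand{\pp}{\mathfrak p}

\title{The binary additive divisor problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N37, 11F72; Secondary 11F41, 11F70, 11R47}
\keywords{Additive divisor problem, number fields, torus periods, exceptional eigenvalues}

\begin{document}

\begin{abstract}
Let $F$ be a number field and let $\tau(\nu)$ be the number of ideals dividing an integer $\nu$ of $F$. For a fixed integer $h\ne0$ of $F$ we prove an asymptotic formula for
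$$\sum_{\nu}\tau(\nu)\tau(\nu+h),$$
where $\nu$ runs, without smoothing, over a product of intervals and ellipses of volume $\asymp X$. The error term is $O(X^{\frac23+\varepsilon})$ for every totally real field and $O(X^{\frac34+\varepsilon})$ for every number field. These exponents are unconditional, and they do not depend on the degree, the class number, or the proportions of the region. In particular, for every imaginary quadratic field the sum over $N(\nu)\le X$ equals $XP(\log X)+O(X^{\frac34+\varepsilon})$ with a quadratic polynomial $P$.
\end{abstract}

\maketitle

\section{\large\bf Introduction}

Let $\tau(m)$ be the number of positive divisors of $m$, and let $h$ be a positive integer. The binary additive divisor problem asks for the asymptotic behavior of
\begin{equation}\label{classical}
\sum_{m\le X}\tau(m)\tau(m+h).
\end{equation}
Ingham \cite{In} found the leading term. Estermann \cite{Es} showed that \eqref{classical} equals $XP(\log X)+O(X^{\frac{11}{12}+\varepsilon})$ for a quadratic polynomial $P$. Heath-Brown \cite{HB} lowered the exponent to $\frac56$ using Weil's bound for Kloosterman sums, and Deshouillers and Iwaniec \cite{DI} reached $\frac23$ using the spectral theory of Maass forms. See \cite{Mo1} for an exact spectral formula and for more of the history.

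Much less is known over a number field. Motohashi \cite{Mo2} proposed the problem for imaginary quadratic fields and conjectured an asymptotic formula over $\mathbb Z[i]$. For that ring Savastru and Varbanets \cite{SV} gave a formula with the exponent $\frac56$. Parkkonen and Paulin \cite{PP} (see also \cite{Div}) treated all imaginary quadratic fields, with $h=1$ and with divisors counted as elements, by counting common perpendiculars between divergent geodesics. They obtain the term of size $X(\log X)^2$ with an error $O(X\log X)$.

For sums with smooth weights, Bruggeman and Motohashi found spectral decompositions over real quadratic fields of class number one \cite{BM1} and over $\mathbb Q(i)$ \cite{BM2}. Smooth sums of cusp form coefficients were treated by Blomer and Harcos \cite{BH} over totally real fields and by Maga \cite{Ma} in general. We know of no power saving for the unsmoothed divisor sum over any field other than $\mathbb Q$ and $\mathbb Q(i)$.

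In this paper we obtain the complete main term and a power saving over every number field. We need some definitions in order to state the results.

\begin{definition}{\bf (The field $F$ and the shift $h$)}
Throughout, $F$ is a fixed number field of degree $n$ with ring of integers $\OO$, and $h\in\OO$ is fixed and nonzero. The letter $v$ denotes an archimedean place, $n_v=[F_v:\mathbb R]$, and $|\cdot|$ is the ordinary absolute value on $F_v$. For $x\in F_\infty=\prod_vF_v$ put $N(x)=\prod_v|x_v|^{n_v}$. The measure $dx$ on $F_\infty$ gives $\OO$ covolume one. For $0\ne\nu\in\OO$ let $\tau(\nu)$ be the number of integral ideals dividing $\nu$, and let $\sigma_s(\nu)=\sum_{\mathfrak d\mid\nu}N(\mathfrak d)^s$. Finally $\rho_F$ is the residue of $\zeta_F(s)$ at $s=1$.
\end{definition}

\begin{definition}{\bf (The region $B(R)$)}
For a tuple $R=(R_v)$ of positive numbers put $X=\prod_vR_v^{n_v}$. Let $B(R)$ be the set of $x\in F_\infty$ such that
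$$|x_v|\le R_v\quad(v\text{ real}),\qquad\quad |x_v|+|x_v+h_v|\le2R_v\quad(v\text{ complex}).$$
\end{definition}

The ellipse at a complex place differs from the disc of radius $R_v$ only within a bounded distance of the boundary.

\begin{theorem}\label{Main}{\bf (Asymptotic formula with sharp cutoff)}
Put $\omega_F=\frac23$ if $F$ is totally real and $\omega_F=\frac34$ otherwise. There are constants $c_0,c_1,R_0$, depending only on $F$ and $h$, with the following property. Let
$$\mathcal P_h(x)=\frac{\rho_F^2\,\sigma_{-1}(h)}{\zeta_F(2)}\,\log N(x)\,\log N(x+h)+c_1\log N\big(x(x+h)\big)+c_0 .$$
If $R_v\ge R_0$ for all $v$, then for every $\varepsilon>0$
$$\sum_{\substack{\nu\in\OO\cap B(R)\\ \nu\ne0,-h}}\tau(\nu)\tau(\nu+h)=\int_{B(R)}\mathcal P_h(x)\,dx+O_{F,h,\varepsilon}\big(X^{\omega_F+\varepsilon}\big).$$
\end{theorem}

If all the radii are equal and we insist on discs and on a main term of the classical shape, the result reads as follows.

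\begin{theorem}\label{Discs}{\bf (Sums over polydiscs)}
Suppose that $F$ has $r_1$ real places, $r_2$ complex places and discriminant $D_F$. There is a quadratic polynomial $P$ with leading coefficient $2^{r_1}(2\pi)^{r_2}|D_F|^{-\frac12}\rho_F^2\,\sigma_{-1}(h)/\zeta_F(2)$ such that, as $X\to\infty$,
$$\sum_{\substack{\nu\in\OO,\ \nu\ne0,-h\\ \max_v|\nu_v|\le X^{1/n}}}\tau(\nu)\tau(\nu+h)=XP(\log X)+O\big(X^{\omega_F+\varepsilon}+X^{1-\frac1n+\varepsilon}\big).$$
In particular, if $F$ is imaginary quadratic then
$$\sum_{\substack{N(\nu)\le X\\ \nu\ne0,-h}}\tau(\nu)\tau(\nu+h)=XP(\log X)+O\big(X^{\frac34+\varepsilon}\big).$$
\end{theorem}

\begin{remark}
Theorem \ref{Main} extends the exponent of Deshouillers and Iwaniec to all totally real fields. Over $\mathbb Z[i]$, Theorem \ref{Discs} improves $\frac56$ to $\frac34$, which corresponds to the Lax--Phillips exponent \cite{LP} for lattice points in hyperbolic $3$-space. We do not claim that these exponents are optimal, and we have not pursued uniformity in $h$.
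\end{remark}

\section{\large\bf Basic Notation}

The letter $C$ denotes a constant, not always the same, which depends only on $F$ and $h$. We put $L=X^\varepsilon$ and write $A\lesssim B$ for $A\ll L^CB$. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$. We may assume that $X$ is large.

Let $\A$ be the adele ring of $F$ and $|\cdot|_\A$ the idelic norm. At a finite place $\pp$ we normalize $dx$ and $d^\times x$ so that $\OO_\pp$ and $\OO_\pp^\times$ have measure one. We factor the measure $dx$ on $F_\infty$ into local measures and put $d^\times x=dx/|x|^{n_v}$ at $v$. Then $F\backslash\A$ has measure one, and by Tate's thesis
$$\int_{F^\times\backslash\A^\times}\phi(|x|_\A)\,d^\times x=\rho_F\int_0^\infty\phi(u)\,\frac{du}u .$$

Let $G={\rm PGL}(2)$. We write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $\xi(g)=bc/\det g$, so that $1+\xi(g)=ad/\det g$. Put
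$$\tor(x)=\begin{pmatrix}x&0\\0&1\end{pmatrix},\quad \uni(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\quad \iota=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad [\alpha,\beta,z]=\begin{pmatrix}\alpha&\alpha\beta-z\\1&\beta\end{pmatrix}.$$
The last matrices parametrize the set $c\ne0$. We have $1+\xi([\alpha,\beta,z])=\alpha\beta/z$ and
\begin{equation}\label{torus}
\tor(x)^{-1}[\alpha,\beta,z]\,\tor(y)=\big[\alpha/x,\ \beta/y,\ z/(xy)\big].
\end{equation}
At every place, the Haar measure $dg$ is $d\alpha\,d\beta\,d^\times z$ divided by the normalized absolute value of $z$.

\begin{definition}{\bf (Orbital integrals)}
For a function $f$ on $G$ over a completion of $F$, and $\xi\ne0,-1$, put
$$I(f,\xi)=\iint f\big([\alpha,\beta,\alpha\beta/(1+\xi)]\big)\,d^\times\alpha\,d^\times\beta .$$
\end{definition}

At an archimedean place a change of variables gives
\begin{equation}\label{fiber}
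\int_{G(F_v)}f(g)\,\phi(\xi(g))\,dg=\int_{F_v}I(f,\xi)\,\phi(\xi)\,d\xi .
\end{equation}
Elements of $G_v=G(F_v)$ are represented by matrices of determinant $\pm1$ if $v$ is real and $1$ if $v$ is complex. We put $\|g\|^2=|a|^2+|b|^2+|c|^2+|d|^2$. Thus $\frac12\|g\|^2$ is the hyperbolic cosine of the distance by which $g$ moves the base point of hyperbolic $(n_v+1)$-space. We also put
$$\rr(g)=\log\big(\tfrac12\|g\|^2\big),\qquad r(\xi)=\log\big(|\xi|+|1+\xi|\big).$$

Let $U_v$ be ${\rm PSO}(2)$ or ${\rm PSU}(2)$. Each $U_v$-type occurs at most once in an irreducible unitary representation $\pi$ of $G_v$. Let $\Delta_U$ and $\Delta_G$ be the nonnegative Laplacians of $U_v$ and $G_v$, normalized so that $\Delta_G-2\Delta_U$ is a multiple of the Casimir operator.

\begin{definition}{\bf (Basic vectors)}
A basic vector of $\pi$ is a unit vector $e$ lying in a single $U_v$-type. We define $\ell(e),T(e)\ge1$ by
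$$(1+\Delta_U)e=\ell(e)^2e,\qquad(1+\Delta_G)e=T(e)^2e .$$
\end{definition}

Lie derivatives of $e$ of order $j$ have norm $O_j(T(e)^j)$. By the classification of unitary representations, if $T(e)\ge C\ell(e)$ then $\pi$ is a tempered principal series with spectral parameter $|t|\asymp T(e)$.

\begin{definition}{\bf (The constant $\theta$)}
Put $\sigma(\pi)=0$ if $\pi$ is tempered. If $\pi$ is, up to a twist by the sign character, the complementary series induced from $|\cdot|^{n_v\sigma}$ and $|\cdot|^{-n_v\sigma}$ with $0<\sigma<\frac12$, put $\sigma(\pi)=\sigma$. Let $\theta=\frac7{64}$.
\end{definition}

Blomer and Brumley \cite{BB} proved that $\sigma(\pi_v)\le\theta$ for every cuspidal representation $\pi$ of $G(\A)$.

\begin{lemma}\label{count}{\bf (Two counting bounds)}

{\rm(1)} A product of intervals and discs in $F_\infty$ of volume $V$ contains $O(1+V)$ points of $\OO$. The same holds for any lattice whose nonzero points $x$ satisfy $N(x)\gg1$.

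{\rm(2)} Let $g\in\uni(\A)\tor(x)$ and $g'\in\uni(\A)\tor(y)$ with $\frac12\le|x|_\A,|y|_\A\le V$. There are $O(V^C)$ elements $\gamma\in G(F)$ for which $g^{-1}\gamma g'$ has finite part in a fixed compact set and archimedean components of norm at most $V$.
\end{lemma}

\begin{proof}
A product set of sufficiently small volume contains at most one lattice point, as one sees by taking the norm of a difference. Subdividing one factor gives (1). In (2), after multiplying on the left by $G(F)$, we may assume that $g$ lies in a fixed compact set times $\tor(u)$, where $u=|x|_\A^{1/n}$ at each archimedean place, and likewise for $g'$. In the adjoint representation the entries of $\gamma$ then have bounded denominators and conjugates of size $O(V^C)$.
\end{proof}

\section{\large\bf Overview of the proofs}

We cut the indicator function of $B(R)$ into smooth pieces, in the variable $\xi=x/h$. Fix a large constant $M_0$, a large power of two $K_0$, and a Schwartz function $\phi(t)=\int\hat\phi(\lambda)e^{i\lambda t}d\lambda$ with $\hat\phi$ supported in $\frac12\le|\lambda|\le2$.

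\begin{definition}\label{weights}{\bf (Local weights)}
A local weight at $v$, of size $M$ and frequency $K$, is a function $W_v$ on $F_v$ of one of three kinds.
\begin{itemize}
\item[(a)] A fixed function in $C_c^\infty(F_v)$. Here $M=K=1$.
\item[(b)] A smooth function $w$ supported in $M\le|\xi|\le4M$, where $M\ge M_0$, whose derivatives of order $j$ are $O_j(M^{-j})$. Here $K=1$.
\item[(c)] A function $w(\xi)\,\phi\big(K(r(\xi)-r_*)\big)$ with $w$ as in {\rm(b)}, $r_*\in\mathbb R$ and $K>K_0$.
\end{itemize}
\end{definition}

Both theorems follow from the next estimate.

\begin{proposition}\label{Key}{\bf (Sums with oscillating weights)}
Let $W=\prod_vW_v$, where $W_v$ has size $M_v\ll R_v$ and frequency $K_v$. Put
$$Z=\prod_vK_v,\qquad Q=\prod_vK_v^{n_v},\qquad S(W)=\sum_{\nu\in\OO,\ \nu\ne0,-h}\tau(\nu)\tau(\nu+h)\,W(\nu/h).$$
If $Z\le X$, then
$$S(W)-\int_{F_\infty}W(x/h)\,\mathcal P_h(x)\,dx\ \lesssim\ X^{\frac12}Q^{\frac12}\Big(1+\frac X{Z^4}\Big)^{\theta}.$$
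\end{proposition}

We write $S(W)$ as the integral of an automorphic kernel over two copies of the diagonal torus, as in Jacquet's relative trace formula \cite{Ja}. Many test functions have orbital integral $W$. In \S\ref{sec:test} we choose one that oscillates only through $\|g\|$, so that only small $U_v$-types take part in its spectral expansion. This is what gives the exponent $\frac34$ at complex places. Radial kernels have been integrated over pairs of geodesics before; see for instance \cite{Ts}.

The main term comes from the constant terms of the kernel and is computed in \S\ref{sec:geom}. What remains is bounded by local operator norms (\S\ref{sec:local}) times a mean square of torus periods (\S\ref{sec:periods}). We estimate that mean square by positivity and counting, without Kloosterman sums. Grimmelt and Merikoski \cite{GM} have used the same principle for determinant equations over $\mathbb Q$.

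In a field of large degree, a representation can have a large spectral parameter at one place and be nontempered at all the others. Applying $\sigma(\pi_v)\le\theta$ to each such representation would make the exponents worse. We show instead that these representations are rare, by a counting argument in the manner of Sarnak and Xue \cite{SX}. This accounts for the factor $Z^4$ in Proposition \ref{Key}.

\section{\large\bf Test functions with prescribed orbital integrals}\label{sec:test}

\begin{proposition}\label{test}{\bf (The function $f_v$)}
For every local weight $W_v$ there is $f_v\in C_c^\infty(G_v)$ with $I(f_v,\xi)=W_v(\xi)$ for $\xi\ne0,-1$. For kind {\rm(a)} it is a fixed function. For kinds {\rm(b)} and {\rm(c)} it has the form
\begin{equation}\label{shape}
f_v(g)=\kappa(\rr(g))\,\Psi(g),
\end{equation}
with the following properties.

{\rm(1)} All four entries of $g$ have size $\asymp\sqrt M$ on the support of $\Psi$. For each sign of the determinant, $\Psi$ is the restriction of a function of the entries whose derivatives of order $j$ are $O_j(M^{-j/2})$.

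{\rm(2)} For kind {\rm(b)}, $\kappa=1$. For kind {\rm(c)}, $\kappa(r)=\int m(\lambda)e^{i\lambda(r-r_*)}d\lambda$, where $m$ is supported in $K/2\le|\lambda|\le2K$ and $m^{(j)}\ll_jK^{-j}$.
\end{proposition}

\begin{proof}
The map $(x,y,\xi)\mapsto\tor(x)^{-1}[1,1+\xi,1]\,\tor(y)$ is a diffeomorphism from $F_v^\times\times F_v^\times\times F_v$ onto the open set $ac\ne0$. For kind (a), take $W_v(\xi)$ times a bump function of $(x,y)$ of integral one.

For the other kinds put $p=|a|-|d|$ and $q=|b|-|c|$. Since $|ad|=|1+\xi|$ and $|bc|=|\xi|$, we have the identity
\begin{equation}\label{morse}
\|g\|^2=2\big(|\xi|+|1+\xi|\big)+p^2+q^2 .
\end{equation}
In particular $y(g):=\rr(g)-r(\xi(g))\ge0$. Fix $\xi$. The measure $d^\times\alpha\,d^\times\beta$ pushes forward to a constant multiple of $du\,du'$, where $u=\log|a/d|$ and $u'=\log|b/c|$. The map $(u,u')\mapsto(p,q)$ is a diffeomorphism of $\mathbb R^2$, with
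$$dp\,dq=\tfrac14(|a|+|d|)(|b|+|c|)\,du\,du'.$$
By \eqref{morse}, $dp\,dq$ pushes forward to $\pi\|g\|^2dy$. Hence for a suitable constant multiple $J(g)$ of $(|a|+|d|)(|b|+|c|)/\|g\|^2$, and any integrable $\Phi$,
\begin{equation}\label{abel}
I\big(J\cdot(\Phi\circ y),\,\xi\big)=\int_0^\infty\Phi(y)\,dy .
\end{equation}

Fix a smooth $\eta\ge0$ on $[0,\infty)$ which is $1$ near $0$, vanishes for $y\ge2$, and has integral one. Put $\Psi(g)=w(\xi(g))\,\eta(y(g))\,J(g)$. On its support $|ad|\asymp|bc|\asymp\|g\|^2\asymp M$, which gives (1). By \eqref{abel}, the function \eqref{shape} has orbital integral
$$w(\xi)\int_0^\infty\kappa(r(\xi)+y)\,\eta(y)\,dy .$$
This settles kind (b). For kind (c) we take $m(\lambda)=K^{-1}\hat\phi(\lambda/K)/\eta_+(\lambda)$, where
$$\eta_+(\lambda)=\int_0^\infty\eta(y)e^{i\lambda y}dy=\frac i\lambda\Big(1+\int_0^\infty\eta'(y)e^{i\lambda y}dy\Big).$$
The last integral is a Schwartz function of $\lambda$, so (2) holds if $K_0$ is large.
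\end{proof}

We note some consequences. All left and right Lie derivatives of $\Psi$ are bounded. For kind (c) we have $\kappa^{(j)}\ll K^{j+1}$, and for every $j\ge0$ the function $\kappa$ has a $j$-fold primitive of $L^1$ norm $O_j(K^{-j})$. Using polar coordinates on hyperbolic space we get, for all three kinds,
\begin{equation}\label{L1}
\int_{G_v}|f_v(g)|\,dg\ll M^{n_v}.
\end{equation}
The form \eqref{shape} and properties (1) and (2) are preserved when $f_v$ is translated by $\iota$ on either side. All our estimates for $f_v$ therefore apply to these translates too.

\begin{lemma}\label{unip}{\bf (Unipotent integrals)}
Let $W_v$ be of kind {\rm(c)}, and let $f_v^\sharp$ be the indicator function of the set $\|g\|^2\le CM$, with $C$ large. Then
$$\int_{F_v}f_v(\uni(\alpha)g)\,d\alpha\ \ll_A\ K^{-A}\int_{F_v}f_v^\sharp(\uni(\alpha)g)\,d\alpha ,$$
and the same holds with $g\,\uni(\alpha)$ in place of $\uni(\alpha)g$.
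\end{lemma}

\begin{proof}
We may assume that $g$ lies in the support of $\Psi$. Then the integral on the right is $\gg1$, and the integrand on the left is supported in $\alpha\ll1$. With $E=|c|^2+|d|^2\asymp M$ we have
$$\|\uni(\alpha)g\|^2=E\,|\alpha-\alpha_0|^2+E^{-1}$$
for some $\alpha_0$. Hence $|\alpha-\alpha_0|\asymp1$ on the support, and the gradient of $\rr(\uni(\alpha)g)$ is $\asymp1$ there. Insert the Fourier integral for $\kappa$ and integrate by parts in $\alpha$. For $g\,\uni(\alpha)$, use columns in place of rows.
\end{proof}

\section{\large\bf The geometric side}\label{sec:geom}

Proposition \ref{Key} is trivial if every $W_v$ is of kind (a), so we exclude this case from now on. Let $f_{h,\pp}$ be the indicator function of the image in $G(F_\pp)$ of the matrices over $\OO_\pp$ with determinant in $h\OO_\pp^\times$. Put
$$f=\prod_\pp f_{h,\pp}\prod_vf_v,\qquad \KK_f(g,g')=\sum_{\gamma\in G(F)}f(g^{-1}\gamma g').$$
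At one place at least, $f_v$ vanishes on all matrices with a zero entry. Integrals over $x$ and $y$ are taken over $F^\times\backslash\A^\times$ with respect to $d^\times x\,d^\times y$, unless we say otherwise.

\begin{proposition}\label{rtf}
We have $\displaystyle S(W)=\iint\KK_f(\tor(x),\tor(y))$.
\end{proposition}

\begin{proof}
Only $\gamma$ with four nonzero entries contribute. These are the matrices $[\alpha,\beta,\alpha\beta/(1+\xi)]$ with $\alpha,\beta\in F^\times$ and $\xi\in F\setminus\{0,-1\}$. By \eqref{torus} the integral unfolds to $\sum_\xi W(\xi)\prod_\pp I(f_{h,\pp},\xi)$. The factor at $\pp$ counts the ways to assign nonnegative valuations to $a,b,c,d$ so that
$${\rm ord}_\pp(bc)={\rm ord}_\pp(h\xi),\qquad{\rm ord}_\pp(ad)={\rm ord}_\pp(h+h\xi).$$
The product over $\pp$ is therefore $\tau(\nu)\tau(\nu+h)$ if $\nu=h\xi\in\OO$, and zero otherwise.
\end{proof}

Fix a smooth $\psi:(0,\infty)\to[0,1]$ with $\psi(u)=0$ for $u\le\frac12$ and $\psi(u)+\psi(1/u)=1$. Let $\Pi_1$ be the operator which replaces a kernel $\KK(g,g')$ by $\int_{F\backslash\A}\KK(\uni(\alpha)g,g')\,d\alpha$, and let $\Pi_2$ be the same operator in the second variable. Define
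\begin{align*}
\mathcal M(f)&=\iint\psi(|x|_\A)\psi(|y|_\A)\,\big(\Pi_1+\Pi_2-\Pi_1\Pi_2\big)\KK_f(\tor(x),\tor(y)),\\
\mathcal E(f)&=\iint\psi(|x|_\A)\psi(|y|_\A)\,(1-\Pi_1)(1-\Pi_2)\KK_f(\tor(x),\tor(y)).
\end{align*}
Only $\gamma$ with $c\ne0$ occur in these kernels, and $|c^2/\det g|_\A\ll X$ on the support of $f$. By \eqref{torus}, both integrands vanish unless $|xy|_\A\ll X$.

Conjugation by $\iota$ sends $\tor(x)$ to $\tor(1/x)$. So Proposition \ref{rtf} gives
\begin{equation}\label{split}
S(W)=\sum_{f'}\big(\mathcal M(f')+\mathcal E(f')\big),
\end{equation}
where $f'(g)$ runs over the four functions $f(g)$, $f(\iota g)$, $f(g\iota)$, $f(\iota g\iota)$.

\begin{proposition}\label{mainterm}{\bf (The main term)}
For suitable constants $c_0,c_1$ which do not depend on $W$,
$$\sum_{f'}\mathcal M(f')-\int_{F_\infty}W(x/h)\,\mathcal P_h(x)\,dx\ \lesssim\ X^{\frac12}.$$
\end{proposition}

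\begin{proof}
The function $\tilde\psi(s)=\int_0^\infty\psi(u)u^{-s-1}du$ continues to $\mathbb C$. Its only pole is at $s=0$ and is simple with residue $1$, and it decays rapidly in vertical strips. For $g\in G(F_\infty)$ put $\mathsf a=\log N(a),\dots,\mathsf d=\log N(d)$.

The $\Pi_1$ terms of $f(g)$ and $f(g\iota)$ add up to $\iint\psi(|x|_\A)\,\Pi_1\KK_f(\tor(x),\tor(y))$. By \eqref{torus},
$$\Pi_1\KK_f(\tor(x),\tor(y))=|x|_\A\sum_{\beta,z\in F^\times}\int_\A f\big([\alpha,\beta/y,z/(xy)]\big)\,d\alpha .$$
After unfolding we obtain the integral of $f([\alpha,\beta,z])\,|\beta/z|_\A\,\psi(|\beta/z|_\A)$ over $\A\times\A^\times\times\A^\times$. Now $\beta/z=cd/\det g$, so by Mellin inversion this equals
\begin{equation}\label{M1}
\frac1{2\pi i}\int_{(1)}\tilde\psi(s)\,\mathcal Z_1(s)\int_{G(F_\infty)}f_\infty(g)\,e^{s(\mathsf c+\mathsf d)}\,dg\,ds,
\end{equation}
where $\mathcal Z_1(s)=\prod_\pp(1-N\pp^{-1})^{-1}\int f_{h,\pp}(g)\,|cd/\det g|_\pp^s\,dg$. The other $\Pi_1$ terms and the $\Pi_2$ terms give \eqref{M1} with $\mathsf c+\mathsf d$ replaced by $\mathsf a+\mathsf b$, $\mathsf a+\mathsf c$ and $\mathsf b+\mathsf d$.

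The kernel $\Pi_1\Pi_2\KK_f(\tor(x),\tor(y))$ depends only on $xy$. Integrating first with $xy$ fixed gives $\rho_F$ times the multiplicative convolution of $\psi$ with itself. Thus the $\Pi_1\Pi_2$ term of $f$ is
\begin{equation}\label{M2}
-\frac1{2\pi i}\int_{(1)}\tilde\psi(s)^2\,\mathcal Z_2(s)\int_{G(F_\infty)}f_\infty(g)\,e^{2s\mathsf c}\,dg\,ds,
\end{equation}
where $\mathcal Z_2(s)=\rho_F\prod_\pp\int f_{h,\pp}(g)\,|c^2/\det g|_\pp^s\,dg$. The other three $f'$ give \eqref{M2} with $\mathsf a,\mathsf b,\mathsf d$ in place of $\mathsf c$.

If $\min(i,j)=0$, the subset of $G(\OO_\pp)$ where $c,d$ have valuations $i,j$ has measure $(1-N\pp^{-1})N\pp^{-i-j}$. It follows that
$$\mathcal Z_1(s)=\frac{\zeta_F(1+s)^2}{\zeta_F(2+2s)}E_1(s),\qquad\mathcal Z_2(s)=\rho_F\frac{\zeta_F(1+2s)}{\zeta_F(2+2s)}E_2(s).$$
The factors $E_i$ come from the primes dividing $h$. They are holomorphic and bounded for $-\frac12+\varepsilon\le{\rm Re}(s)\le1$. Moreover $E_i(0)=\sigma_1(h)$, the number of cosets in the Hecke operator.

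Move the contours to ${\rm Re}(s)=-\frac12+\varepsilon$. At places of kind (a) the archimedean integrands remain locally integrable. By \eqref{L1} and Proposition \ref{test}(1), the new integrals are $\lesssim X^{1/2}$. The only pole crossed is $s=0$. There $\mathcal Z_1\sim c_*s^{-2}$ and $\mathcal Z_2\sim c_*/(2s)$, with $c_*=\rho_F^2\sigma_1(h)/\zeta_F(2)$.

The sum of the eight residues is the integral of $f_\infty$ against a quadratic polynomial in $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ which does not depend on $W$. Its linear part is a multiple of $\mathsf a+\mathsf b+\mathsf c+\mathsf d$. Its quadratic part is
\begin{multline*}
\tfrac12c_*\big((\mathsf c+\mathsf d)^2+(\mathsf a+\mathsf b)^2+(\mathsf a+\mathsf c)^2+(\mathsf b+\mathsf d)^2\big)-c_*\big(\mathsf a^2+\mathsf b^2+\mathsf c^2+\mathsf d^2\big)\\
=c_*(\mathsf a+\mathsf d)(\mathsf b+\mathsf c).
\end{multline*}
We have $\mathsf a+\mathsf d=\log N(1+\xi)$ and $\mathsf b+\mathsf c=\log N(\xi)$. The proposition now follows from \eqref{fiber} and the substitution $x=h\xi$.
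\end{proof}

\section{\large\bf The spectral side (local estimates)}\label{sec:local}

In this section $\pi$ is an irreducible unitary representation of $G_v$.

\begin{proposition}\label{local}{\bf (Bounds for $\pi(f_v)$)}
Let $e,e'$ be basic vectors of $\pi$. Write $\ell,T$ and $\ell',T'$ for their parameters, and put $\Lambda=\langle\pi(f_v)e',e\rangle$.
\begin{itemize}
\item[(i)] $\Lambda\ll_A(MK)^C(\ell\ell')^{-A}\big(1+(T+T')/K\big)^{-A}$.
\item[(ii)] For kind {\rm(c)}, $\Lambda\ll_AM^{n_v}\big(\min(T,T')/K\big)^A$.
\item[(iii)] If $\pi$ is infinite dimensional and $\sigma(\pi)\le\theta$, then $\Lambda\ll(\ell\ell')^CM^{n_v(\frac12+\sigma(\pi))+\varepsilon}$.
\item[(iv)] If $\pi$ is a tempered principal series, then for kind {\rm(c)} $\Lambda\ll M^{\frac{n_v}2+\varepsilon}K^{-\frac{n_v}2}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Move powers of $\Delta_U$ and $\Delta_G$ from $e$ and $e'$ onto $f_v$. Each Lie derivative costs $O(K)$. Derivatives along $U_v$ cost only $O(1)$, because $\rr$ is $U_v$-invariant on both sides.

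(ii) Use Cartan coordinates $g=u\,\tor(e^s)\,u'$, and take $\rr=\log\cosh s$ as the radial variable. This is harmless because $s\ge1$ on the support. The density of Haar measure and its derivatives are $O(M^{n_v})$. The $j$th radial derivative of $\Psi(g)\langle\pi(g)e',e\rangle$ is $O(\min(T,T')^j)$. Integrate by parts $A$ times, using the primitives of $\kappa$.

(iii) We use the standard bound for matrix coefficients
$$\langle\pi(g)e',e\rangle\ll_\varepsilon(\ell\ell')^C\,\|g\|^{-n_v(1-2\sigma(\pi))+\varepsilon},$$
which is uniform in $\pi$. See \cite{CHH} for tempered $\pi$ and \cite[\S2.5]{MV} in general. Combine it with \eqref{L1}.

(iv) Realize $\pi$ in a space of square integrable functions on the maximal compact subgroup. By the Iwasawa decomposition, $\pi(f_v)$ is then an integral operator whose kernel is a constant multiple of $\int_{\mathbb R}\mathcal A(s)e^{its}ds$, with $t$ real and
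$$\mathcal A(s)=\int_{F_v}f_v\left(u^{-1}\begin{pmatrix}e^{s/2}&z\\0&e^{-s/2}\end{pmatrix}u'\right)dz .$$
It suffices to bound $\int|\mathcal A(s)|\,ds$ uniformly in $u,u'$. Replacing $z$ by $\sqrt M\,z$ gives
$$\mathcal A(s)=M^{\frac{n_v}2}\int m(\lambda)e^{-i\lambda r_*}\int_{F_v}\big(\cosh s+\tfrac12M|z|^2\big)^{i\lambda}\,\Psi_s(z)\,dz\,d\lambda .$$
Here $\Psi_s$ has bounded derivatives and is supported where $\cosh s+\frac12M|z|^2\asymp M$. In particular $s\ll\log M$.

If $M^{-1}\cosh s$ is less than a small constant, then $|z|\asymp1$ on the support. There is no stationary point, and $\mathcal A(s)\ll_AM^{n_v/2}K^{-A}$.

Otherwise $\cosh s\asymp M$. The only stationary point is $z=0$, and it is uniformly nondegenerate. By stationary phase the inner integral is $(\cosh s)^{i\lambda}m_s(\lambda)$ with $m_s^{(j)}(\lambda)\ll K^{-n_v/2-j}$ for $|\lambda|\asymp K$. Two integrations by parts in $\lambda$ give
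$$\mathcal A(s)\ll M^{\frac{n_v}2}K^{1-\frac{n_v}2}\big(1+K|\log\cosh s-r_*|\big)^{-2}.$$
In this range $|s|\ge1$, since $M_0$ is large. Integrating over $s$ proves (iv).
\end{proof}

The next lemma says that a functional which varies slowly along the torus cannot concentrate on one weight.

\begin{lemma}\label{spread}{\bf (Spreading over weights)}
Let $v$ be real and let $\pi$ be a tempered principal series with Laplace eigenvalue $\frac14+t^2$, where $|t|\ge1$. Let $e_k$ be a unit vector of weight $2k$, and let $\mathsf H$ be the generator of $s\mapsto\tor(e^s)$. For every linear functional $P$ on the span of the $e_k$,
$$|P(e_k)|^2\ll\frac1{|t|}\sum_{0\le i\le2|t|}\Big(|P(e_{k+i})|^2+|P(\mathsf He_{k+i})|^2\Big).$$
\end{lemma}

\begin{proof}
We have $\mathsf He_{k+1}=\alpha_{k+1}e_{k+2}-\overline{\alpha_k}\,e_k$ with $|\alpha_k|=\frac12|k+\frac12+it|$. Hence
$$|P(e_k)|\le\big(1+|t|^{-1}\big)|P(e_{k+2})|+2|t|^{-1}|P(\mathsf He_{k+1})| .$$
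For $0\le j\le|t|$, iteration gives
$$|P(e_k)|\ll|P(e_{k+2j})|+|t|^{-1}\sum_{0\le i\le2|t|}|P(\mathsf He_{k+i})|.$$
Square this, apply the Cauchy--Schwarz inequality, and average over $j$.
\end{proof}

For $Y\ge1$ let $\mu_Y$ be $Y^{n_v/2}$ times the invariant probability measure on the set of $U_v$-conjugates of $\tor(Y)$. The operator $\pi(\mu_Y)$ commutes with $U_v$, so it multiplies a basic vector $e$ by a scalar $\hat\mu_Y(e)$.

\begin{lemma}\label{amp}{\bf (Detecting the complementary series)}
If $\pi$ is infinite dimensional and $\sigma(\pi)\le\theta$, then
$$Y^{2n_v\sigma(\pi)}\ll\ell(e)^2\big(1+|\hat\mu_Y(e)|^2\big).$$
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(\pi)$ and $\ell=\ell(e)$. We may assume that $Y^{2n_v\sigma}\ge C\ell^2$. Realize $\pi$ on functions on the sphere $F_v\cup\{\infty\}$. The element $\tor(Y)$ acts by the substitution $z\mapsto Yz$, followed by multiplication by the spherical derivative $Y(1+|z|^2)/(1+Y^2|z|^2)$ raised to the power $n_v(\frac12+\sigma)$.

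The scalar $\hat\mu_Y(e)$ is $Y^{n_v/2}$ times the normalized trace of $\tor(Y)$ on the $U_v$-type of $e$, which does not depend on the inner product. This type consists of spherical harmonics of some degree $l$, with $l+1\asymp\ell$. Let $\mathcal Y(z,z')$ be its reproducing kernel, normalized by $\mathcal Y(z,z)=1$. After the substitution $z\mapsto z/Y$ we find, for a constant $c>0$,
$$\hat\mu_Y(e)=c\,Y^{n_v\sigma}\int_{F_v}\big(1+|z|^2\big)^{-n_v(\frac12+\sigma)}\big(1+|z/Y|^2\big)^{n_v(\sigma-\frac12)}\,\mathcal Y(z/Y,z)\,dz .$$
Replacing $z/Y$ by $0$ changes the integral by
$$\ll\ell\int_{F_v}(1+|z|^2)^{-n_v(\frac12+\sigma)}\min(1,|z|/Y)\,dz\ll\sigma^{-1}\ell\,Y^{-2n_v\sigma}.$$
The resulting integral is classical. Up to a factor of size $\asymp1$ it equals
$$\frac{\Gamma(2\sigma)}{\Gamma(\frac12+\sigma+l)\,\Gamma(\frac12+\sigma-l)}\quad(v\text{ real}),\qquad\frac{\Gamma(2\sigma)^2}{\Gamma(2\sigma+l+1)\,\Gamma(2\sigma-l)}\quad(v\text{ complex}).$$
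By the reflection formula both have size $\asymp\sigma^{-1}\ell^{-2n_v\sigma}\gg\sigma^{-1}\ell^{-1}$. This dominates the error when $C$ is large, and so $|\hat\mu_Y(e)|\gg\ell^{-1}Y^{n_v\sigma}$.
\end{proof}

\section{\large\bf The spectral side (torus periods)}\label{sec:periods}

We write $\int d\pi$ for the spectral decomposition of $L^2(G(F)\backslash G(\A))$, restricted to representations unramified at all finite places; see \cite{GJ}. It includes the cuspidal representations, the one-dimensional representations, and the unitary Eisenstein series. The last are tempered at every place.

In each $\pi$ we choose an orthonormal basis of the vectors fixed by $\prod_\pp G(\OO_\pp)$, consisting of tensor products $e$ of basic vectors $e_v$. We write $e(g)$ for the corresponding automorphic form. Then
\begin{equation}\label{expansion}
\KK_f(g,g')=\int\lambda_\pi\sum_{e,e'}\ \prod_v\langle\pi_v(f_v)e'_v,e_v\rangle\ e(g)\overline{e'(g')}\,d\pi,
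\end{equation}
where the Hecke eigenvalue $\lambda_\pi$ is $O_h(1)$.

For a function $\Phi$ on $G(F_\infty)$, let $\KK_\Phi$ be the kernel of $\Phi$ times the indicator function of $\prod_\pp G(\OO_\pp)$. Let $P$ be a compactly supported measure on $G(F)\backslash G(\A)$, let $\varphi\in C_c^\infty(G(F_\infty))$, and put $\varphi^*(g)=\overline{\varphi(g^{-1})}$. Up to a normalizing constant, the spectral decomposition gives
\begin{equation}\label{bessel}
\int\sum_e\big|P(\pi(\varphi)e)\big|^2d\pi=\iint\KK_{\varphi*\varphi^*}(g,g')\,dP(g)\,d\overline P(g').
\end{equation}

By a \emph{bump of radius $\delta$} on $G_v$ we mean a smooth nonnegative function of integral one and size $O(\delta^{-3n_v})$, supported within $\delta$ of the identity and invariant under conjugation by $U_v$. It multiplies a basic vector $e$ by a scalar $1+O(\delta T(e))$. Taking bumps for $\varphi$ and a point mass for $P$, we deduce from \eqref{bessel} and Lemma \ref{count}(2) that
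\begin{equation}\label{crude}
\int\sum_{\max_vT(e_v)\le T}|e(g)|^2\,d\pi\ll(T|x|_\A)^C\qquad\big(g\in\uni(\A)\tor(x),\ |x|_\A\ge\tfrac12\big).
\end{equation}

\begin{definition}{\bf (The period $P_H$ and the family $\mathcal F$)}
Put $H=QL$ and $\psi_H(u)=\psi(u)\psi(2H/u)$, and let
$$P_H(e)=\int\psi_H(|x|_\A)\,e(\tor(x))\,d^\times x .$$
Let $\mathcal S$ be the set of places with $K_v>L^3$. Let $\mathcal F$ be the set of basis vectors $e$ of infinite dimensional representations such that
$$\ell(e_v)\le L\ \text{ and }\ T(e_v)\le K_vL\quad\text{for all }v,\qquad T(e_v)\ge K_v/L\quad\text{for }v\in\mathcal S.$$
\end{definition}

If $e\in\mathcal F$ and $v\in\mathcal S$, then $T(e_v)\ge L\,\ell(e_v)$. Hence $\pi_v$ is a tempered principal series, with spectral parameter $|t|\gg K_v/L$.

\begin{proposition}\label{sieve}{\bf (Mean square of periods)}
For $v\notin\mathcal S$ let $1\le Y_v\le X$, and suppose that $\prod_{v\notin\mathcal S}Y_v^{n_v}\ll Z^2$. Then
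$$\int\sum_{e\in\mathcal F}|P_H(e)|^2\prod_{v\notin\mathcal S}Y_v^{2n_v\sigma(\pi_v)}\,d\pi\ \lesssim\ Q .$$
\end{proposition}

\begin{proof}
\

\noindent$\underline{\text{\bf Step 1: Reduction to a positive kernel.}}$
\vskip5pt

Apply Lemma \ref{spread} at each real $v\in\mathcal S$. Up to powers of $L$ this gains a factor $K_v^{-1}$, and $e_v$ now ranges over basic vectors with $T(e_v)\ll K_vL$. The functional $P_H$ is replaced by finitely many periods of the same form, with the bounded weights $(u\frac d{du})^j\psi_H$. Since
$$Z^2\prod_{v\in\mathcal S\text{ real}}K_v^{-1}\lesssim Q,$$
it suffices to show that each resulting sum is $\lesssim Z^2$.

At all other places we may fix the $U_v$-type of $e_v$, at the cost of a power of $L$. Let $\mathbf e_v$ be the idempotent of that type, a measure on $U_v$ with density $\lesssim1$. Let $b_v$ be a bump of radius $1/(K_vL^2)$. We apply \eqref{bessel} with $\varphi=\prod\varphi_v$, where
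$$\varphi_v=\begin{cases}b_v&v\in\mathcal S\text{ real},\\ \mathbf e_v*b_v&v\in\mathcal S\text{ complex},\\ \mathbf e_v*b_v\ \text{ or }\ \mu_{Y_v}*\mathbf e_v*b_v&v\notin\mathcal S.\end{cases}$$
By Lemma \ref{amp}, our sum is $\lesssim$ the sum of the left sides of \eqref{bessel} over these choices.

We claim that $|\varphi_v*\varphi_v^*|\lesssim\Phi_v$, where
$$\Phi_v(g)=\begin{cases}K_v^3\cdot\mathbf 1\big(g\text{ is within }O(1/K_v)\text{ of }1\text{ or }\iota\big)&v\in\mathcal S\text{ real},\\ K_v^3\cdot\mathbf 1\big(\|g\|^2-2\ll K_v^{-2}\big)&v\in\mathcal S\text{ complex},\\ \|g\|^{-n_v}\cdot\mathbf 1\big(\|g\|\ll Y_v\big)&v\notin\mathcal S.\end{cases}$$
The first case is clear. The second holds because $U_v$ has codimension $3$ in $G_v$. In the third case $|\mu_Y*\mathbf e_v*b_v|\lesssim Y^{-n_v/2}\,\mathbf 1(\|g\|^2\ll Y)$. The claim then follows because two hyperbolic balls of radius $\log Y+O(1)$, with centers at distance $s$, meet in volume $O(Y^{n_v}e^{-n_vs/2})$.

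We may take $\Phi=\prod\Phi_v$ invariant under $\iota$ on both sides. It remains to prove that
\begin{equation}\label{positive}
\iint\limits_{(4H)^{-1}\le|x|_\A,\,|y|_\A\le4H}\KK_\Phi(\tor(x),\tor(y))\ \lesssim\ Z^2 .
\end{equation}

\vskip8pt
\noindent$\underline{\text{\bf Step 2: Matrices with a zero entry.}}$
\vskip5pt

These form six double cosets of the diagonal torus. By the invariance under $\iota$, it is enough to treat those of the identity and of $\uni(1)$.

The identity coset contributes $\ll(\log H)\prod_v\int\Phi_v(\tor(u))\,d^\times u$. The local integral is $O(K_v^2)$ for $v\in\mathcal S$ and $O(1)$ otherwise. So this coset contributes $\lesssim Z^2$.

The coset of $\uni(1)$ unfolds to an integral over $x,y\in\A^\times$, in which the test function is evaluated at $\left(\begin{smallmatrix}y/x&1/x\\0&1\end{smallmatrix}\right)$. We insert the factor $(16H^2/|xy|_\A)^{\frac12+\varepsilon}\ge1$ and drop the conditions on $x$ and $y$. At a finite place $y/x$ must be a unit and $1/x$ must be integral, so the finite places give $\zeta_F(1+2\varepsilon)$. The place $v$ gives
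$$\ll\int_{\mathbb R}\int_{F_v}\Phi_v\begin{pmatrix}e^{s/2}&z\\0&e^{-s/2}\end{pmatrix}|z|^{2n_v\varepsilon}\,dz\,ds .$$
This is $\lesssim K_v$ for real $v\in\mathcal S$ and $\lesssim1$ at all other places. The total is $\lesssim H\prod_{v\text{ real}}K_v\lesssim Z^2$.

\vskip8pt
\noindent$\underline{\text{\bf Step 3: The remaining matrices.}}$
\vskip5pt

As in Proposition \ref{rtf}, these contribute at most
$$\sum_{\xi\in\OO,\ \xi\ne0,-1}\tau(\xi)\tau(1+\xi)\prod_vI(\Phi_v,\xi).$$
In a nonzero term, all conjugates of $\xi$ and $1+\xi$ are at most $X^C$ in size, and hence at least $X^{-C}$. So the divisor functions, and the logarithms of these conjugates, are $\lesssim1$. We show that $I(\Phi_v,\xi)\lesssim\sum_j\beta_j\mathbf 1_{D_j}(\xi)$ for certain intervals or discs $D_j$ and numbers $\beta_j>0$ with
\begin{equation}\label{cover}
\sum_j\beta_j\lesssim K_v^2,\qquad\sum_j\beta_j\,{\rm vol}(D_j)\lesssim\begin{cases}1&v\in\mathcal S,\\Y_v^{n_v}&v\notin\mathcal S.\end{cases}
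\end{equation}
We use \eqref{morse} and the coordinates $u,u'$ from the proof of Proposition \ref{test}, in which $p=2|1+\xi|^{1/2}\sinh(u/2)$ and $q=2|\xi|^{1/2}\sinh(u'/2)$.

If $v\notin\mathcal S$, then $I(\Phi_v,\xi)\lesssim(1+|\xi|)^{-n_v/2}$, and it vanishes unless $|\xi|\ll Y_v^2$. Take $D_j=\{|\xi|\le2^j\}$ and $\beta_j=2^{-jn_v/2}$ for $1\le2^j\ll Y_v^2$.

If $v\in\mathcal S$ is real, then $\xi$ lies within $O(K_v^{-2})$ of $0$ or $-1$. One of $u,u'$ is $O(1/K_v)$, so $I(\Phi_v,\xi)\lesssim K_v^2$. Two intervals suffice.

If $v\in\mathcal S$ is complex, then $p,q\ll K_v^{-1}$ and $|\xi|+|1+\xi|-1\ll K_v^{-2}$. By symmetry assume $|\xi|\le|1+\xi|$, and split dyadically according to $|\xi|+K_v^{-2}\asymp\delta$, where $\delta\ll1$. The bounds for $p$ and $q$ give
$$I(\Phi_v,\xi)\lesssim K_v^3\cdot K_v^{-1}\cdot\big(K_v\sqrt\delta\big)^{-1}=K_v/\sqrt\delta .$$
Also $({\rm Im}\,\xi)^2/(2|\xi|)\le|\xi|+{\rm Re}\,\xi\ll K_v^{-2}$. So this range is covered by $O(K_v\sqrt\delta)$ discs of radius $\sqrt\delta/K_v$. It contributes $O(K_v^2)$ and $O(\delta)$ to the two sums in \eqref{cover}.

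By \eqref{cover} and Lemma \ref{count}(1), the sum over $\xi$ is $\lesssim Z^2+\prod_{v\notin\mathcal S}Y_v^{n_v}\ll Z^2$. This proves \eqref{positive}.
\end{proof}

\section{\large\bf Proof of Proposition \ref{Key}}

By \eqref{split} and Proposition \ref{mainterm}, we have to bound the four terms $\mathcal E(f')$. The argument is the same for each, so we treat $\mathcal E(f)$.

\vskip8pt
\noindent$\underline{\text{\bf Step 1: Truncating the torus.}}$
\vskip5pt

Let $H\le|x|_\A\ll X$, and let $g'\in\uni(\A)\tor(y)$ with $\frac12\le|y|_\A\ll X$. Expand $\alpha\mapsto\KK_f(\tor(x)\uni(\alpha),g')$ in a Fourier series. Its frequencies are $mx$ with $m\in F$, and its constant term is $\Pi_1\KK_f(\tor(x),g')$.

The function is invariant under $\prod_\pp\OO_\pp$, so the finite part of a frequency that occurs has norm $O(1)$. The archimedean parts of these frequencies therefore lie in a lattice whose nonzero points have norm $\gg|x|_\A\ge QL$. By integration by parts and Lemma \ref{count}(2), the coefficients are
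$$\ll_AX^C\prod_v\big(1+|(mx)_v|/K_v\big)^{-A}.$$
By Lemma \ref{count}(1), the sum over $m\ne0$ is negligible. The same argument applies in the second variable. Thus we may replace $\psi$ by $\psi_H$ in the definition of $\mathcal E(f)$, with a negligible error.

\vskip8pt
\noindent$\underline{\text{\bf Step 2: Truncating the spectrum.}}$
\vskip5pt

Let $g\in\uni(\A)\tor(x)$ and $g'\in\uni(\A)\tor(y)$ with $\frac12\le|x|_\A,|y|_\A\le4H$. By Proposition \ref{local}(i),(ii) and \eqref{crude}, the infinite dimensional part of \eqref{expansion} may be restricted to $e,e'\in\mathcal F$, with a negligible error. Each $\pi$ has $\lesssim1$ vectors in $\mathcal F$. For such vectors, Proposition \ref{local}(iv) at $v\in\mathcal S$ and Proposition \ref{local}(iii) at $v\notin\mathcal S$ give
\begin{equation}\label{norm}
\prod_v\langle\pi_v(f_v)e'_v,e_v\rangle\ \lesssim\ X^{\frac12}Q^{-\frac12}\prod_{v\notin\mathcal S}M_v^{n_v\sigma(\pi_v)} .
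\end{equation}

\vskip8pt
\noindent$\underline{\text{\bf Step 3: The case where $\mathcal S$ is empty.}}$
\vskip5pt

Here $Z,Q,H\lesssim1$. The one-dimensional representations are annihilated by $1-\Pi_1$. By \eqref{norm} and \eqref{crude}, the rest of the kernel is $\lesssim X^{\frac12+\theta}$ pointwise. Hence $\mathcal E(f)\lesssim X^{\frac12+\theta}$, as required.

\vskip8pt
\noindent$\underline{\text{\bf Step 4: The case where $\mathcal S$ is not empty.}}$
\vskip5pt

Unfold $\Pi_1$ or $\Pi_2$ to an integral over $\uni(\A)$, and apply Lemma \ref{unip} at one place of $\mathcal S$. Together with Lemma \ref{count}(2), this shows that $\Pi_1\KK_f$, $\Pi_2\KK_f$ and $\Pi_1\Pi_2\KK_f$ are negligible in our range. The one-dimensional representations are negligible by Proposition \ref{local}(ii). Using \eqref{expansion}, \eqref{norm} and the Cauchy--Schwarz inequality, we obtain
$$\mathcal E(f)\lesssim1+X^{\frac12}Q^{-\frac12}\int\sum_{e\in\mathcal F}|P_H(e)|^2\prod_{v\notin\mathcal S}M_v^{n_v\sigma(\pi_v)}\,d\pi .$$
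Define $\delta\in[0,1]$ by $X^\delta=\min(X,Z^4)$, and put $Y_v=M_v^{\delta/2}$. Then $\prod Y_v^{n_v}\ll X^{\delta/2}\le Z^2$, and
$$\prod_{v\notin\mathcal S}M_v^{n_v\sigma(\pi_v)}\ll X^{(1-\delta)\theta}\prod_{v\notin\mathcal S}Y_v^{2n_v\sigma(\pi_v)} .$$
Proposition \ref{sieve} now gives $\mathcal E(f)\lesssim X^{\frac12}Q^{\frac12}X^{(1-\delta)\theta}$, which is the asserted bound. \qed

\section{\large\bf Proof of Theorem \ref{Main}}

\noindent$\underline{\text{\bf Step 1: Decomposing the cutoff.}}$
\vskip5pt

After an arbitrarily small increase of the $R_v$, no point of $\OO$ has a component on the boundary of one of the factors of $B(R)$. Let $\chi$ be the indicator function of $(-\infty,0]$. Let $\chi_1$ be its convolution with a function whose Fourier transform is smooth, even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. We take $\phi(t)=\chi_1(t)-\chi_1(t/2)$ in Definition \ref{weights}. This is an odd Schwartz function. With $K$ running over powers of two, we have for $t\ne0$
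\begin{equation}\label{LP}
\chi(t)=\chi_1(K_0t)+\sum_{K>K_0}\phi(Kt),\qquad\sum_{K\ge K'}|\phi(Kt)|\ll(1+K'|t|)^{-2}.
\end{equation}

At each $v$ take a dyadic partition of unity in $\xi=x/h$, consisting of one weight of kind (a) and weights of kind (b). At a real place, let each weight of kind (b) be supported on one half-line. If $R_0$ is large, the boundary of the region meets only $O(1)$ of the supports, and these are of kind (b) with $M\asymp R_v$. On each of them the region is given by an inequality $r(\xi)\le r_*$.

Inserting \eqref{LP}, we write the indicator function of $B(R)$ as a boundedly convergent sum of products $W(x/h)$ of local weights. Put
$$Z_0=X^{1-\omega_F}.$$

\vskip8pt
\noindent$\underline{\text{\bf Step 2: The pieces with $Z\le Z_0$.}}$
\vskip5pt

There are $\lesssim1$ such pieces, and we apply Proposition \ref{Key} to each. Note that $\theta<\frac18$.

If $F$ is totally real, then $Q=Z\le X^{1/3}$. The error is
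$$\lesssim X^{\frac12}Z^{\frac12}+X^{\frac12}Z^{\frac12}(X/Z^4)^{\frac18}\ll X^{\frac23}+X^{\frac58}.$$
In the other case $Q\le Z^2$ and $Z\le X^{1/4}$. The error is
$$\lesssim X^{\frac12}Z\,(X/Z^4)^{\frac14}=X^{\frac34}.$$

\vskip8pt
\noindent$\underline{\text{\bf Step 3: The pieces with $Z>Z_0$.}}$
\vskip5pt

For each such piece there are powers of two $K'_v$ with $1\le K'_v\le K_v$ and $\prod K'_v\asymp Z_0$. There are $\lesssim1$ tuples $(K'_v)$, and we fix one. By \eqref{LP}, the sum of $|W(\xi)|$ over the corresponding pieces is supported in $|\xi_v|\ll R_v$. It is $\lesssim$ a sum of $O(1)$ functions of the form
\begin{equation}\label{tail}
\prod_{v:\,K'_v>1}\big(1+K'_v\,|r(\xi_v)-r_{*,v}|\big)^{-2}\,\mathbf 1\big(|\xi_v|\asymp R_v\big).
\end{equation}

Consider the set where $|\xi_v|\asymp R_v$ and $|r(\xi_v)-r_{*,v}|\le2^j/K'_v$. If $v$ is real, it is covered by $O(2^j)$ intervals of length $R_v/K'_v$. If $v$ is complex, it is covered by $O(2^jK'_v)$ discs of radius $R_v/K'_v$. A product of such intervals and discs has volume $\asymp X/\prod(K'_v)^{n_v}\gg X/Z_0^2\ge1$. By Lemma \ref{count}(1), the sum of \eqref{tail} over the points $\xi=\nu/h$ is therefore $O(X/Z_0)$.

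Since $\tau(\nu)\tau(\nu+h)\lesssim1$, these pieces contribute $\lesssim X/Z_0=X^{\omega_F}$ to the sum in the theorem. They also contribute $\lesssim X/Z_0$ to the integral, because $\mathcal P_h$ has only logarithmic growth and logarithmic singularities. As $\varepsilon$ is arbitrary, Theorem \ref{Main} follows. \qed

\section{\large\bf Proof of Theorem \ref{Discs}}

Put $R=X^{1/n}$, and let $\mathcal D$ be the polydisc $\max_v|x_v|\le1$. Then $R\mathcal D$ lies between the two regions $B\big((R-|h_v|)_v\big)$ and $B\big((R+|h_v|)_v\big)$. The summands are nonnegative, and the integrals of $\mathcal P_h$ over these three sets differ by $\lesssim X/R$. By Theorem \ref{Main}, the sum in Theorem \ref{Discs} equals
$$\int_{R\mathcal D}\mathcal P_h(x)\,dx+O\big(X^{\omega_F+\varepsilon}+X^{1+\varepsilon}/R\big).$$
We have $|\log N(x+h)-\log N(x)|\le\sum_vn_v\big|\log|1+h_v/x_v|\big|$. So replacing $\log N(x+h)$ by $\log N(x)$ changes the integral by $\lesssim X/R$. The substitution $x\mapsto Rx$ then turns it into $XP(\log X)$, where $P$ is quadratic with leading coefficient
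$$\frac{\rho_F^2\,\sigma_{-1}(h)}{\zeta_F(2)}\,{\rm vol}(\mathcal D),\qquad{\rm vol}(\mathcal D)=\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{|D_F|}} .$$
If $F$ is imaginary quadratic, then $R\mathcal D$ is the set $N(x)\le X$, and $X/R=X^{1/2}$. \qed

\end{document}
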